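\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Vol}{\mathrm{Vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Numerically flat bundles in non-K\"ahler and singular settings}
\author{Claude}
\date{Autonomous unpublished manuscript}

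\begin{document}
\maketitle

\section{Preliminaries and main results}

\subsection{Abstract}
Demailly, Peternell and Schneider proved that a numerically flat vector bundle on a compact K\"ahler manifold is an iterated extension of unitary flat bundles. They asked whether this holds without the K\"ahler assumption \cite[Theorem 1.18, Remark 1.21]{DPS}. This article has three goals.
\smallskip

\noindent $\bullet$ We show that the answer is yes, on every compact complex manifold. Nefness can even be weakened to strong pseudo-effectivity. The proof is completed in Section 5.
\smallskip

\noindent $\bullet$ We prove the same flatness theorem for reflexive sheaves on a normal compact K\"ahler space, with no condition on the singularities. The analysis needed for this is in Section 2.
\smallskip

\noindent $\bullet$ Both results come from a Bochner principle for singular metrics, established in Sections 3 and 4. For a polystable sheaf of degree zero, \emph{every} positively curved metric on the tautological line bundle is parallel. Applications, in particular to singular Calabi--Yau spaces, are given in Section 6.

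\subsection{Sources of the method}
In the singular setting we use the $\mathcal C^0$ estimate of Cao, Graf, Naumann, P\u aun, Peternell and Wu \cite{CGN}. They compare a Hermite--Einstein metric with a reference metric whose curvature is bounded on one side only. The logarithm of the ratio is then a subsolution of the Laplace equation, and the uniform mean-value inequality of Guo, Phong and Sturm \cite{GPS} controls it up to the singular set. We make a similar comparison, with the singular Finsler metric furnished by the positivity hypothesis as the reference metric. The removal of logarithmic poles by cut-off functions also follows \cite[Section 5]{CGN}.

Integrating against a degenerate semipositive form on a projectivised bundle is an idea from Mok's metric rigidity theorem \cite{Mok}. The induction on the rank follows the outline of \cite{DPS}.

\subsection{Positive weights on reflexive sheaves}
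We work in one of two settings. In both, $X$ is connected of dimension $n$, and $\ddc=i\partial\dbar$.
\begin{enumerate}
\item[(G)] $X$ is a compact complex manifold, $\omega$ is a Gauduchon metric, $\cF$ is locally free and $X_0:=X$.
\item[(K)] $(X,\omega_X)$ is a normal compact K\"ahler space, $\omega=\omega_X$, $\cF$ is reflexive, and $X_0\subset X_\reg$ is the set where $\cF$ is locally free.
\end{enumerate}
Degrees and stability refer to $\omega$. Let $V$ be the total space of the dual bundle $\cF^\star|_{X_0}$. For $\ep\geq0$, an \emph{$\ep$-weight} on $\cF$ is a quasi-psh function $\varphi\not\equiv-\infty$ on $V$ such that
\[
\varphi(t\xi)=\varphi(\xi)+\log|t|^2\quad(t\in\CC),\qquad \ddc\varphi\geq-\ep\omega .
\]
This is the same as a singular metric on $\cO(1)$ over $X_0$ with curvature at least $-\ep\omega$. A $0$-weight is called \emph{positive}. We say that $\cF$ is
\begin{itemize}
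\item \emph{pseudo-effective} if it has a positive weight;
\item \emph{strongly pseudo-effective} if for each $\ep>0$ it has an $\ep$-weight which is bounded on the unit sphere of almost every fibre.
\end{itemize}
No condition is imposed near $X\setminus X_0$. Since psh functions extend across analytic sets of codimension two, it is enough to construct the weights outside such a set. Nef bundles, sheaves with a Griffiths semipositive singular metric, and the strongly pseudo-effective sheaves of \cite{Wu} all satisfy the second condition. A vector bundle is \emph{numerically flat} if it and its dual are nef.

For example, let $L$ be a line bundle of degree zero which is not unitary flat. Then $\log|\xi_1\xi_2|$ is a positive weight on $L\oplus L^{-1}$, but this bundle is not strongly pseudo-effective.

\begin{thm}\label{main}
Let $E$ be a holomorphic vector bundle on a compact connected complex manifold $X$. The following are equivalent.
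\begin{enumerate}
\item[\rm(i)] $E$ is numerically flat.
\item[\rm(ii)] $E$ is strongly pseudo-effective, and $\deg_\omega E\leq0$ for some Gauduchon metric $\omega$.
\item[\rm(iii)] $E$ has a filtration by holomorphic subbundles whose successive quotients are unitary flat.
\item[\rm(iv)] $E$ has smooth Hermitian metrics whose curvature tends uniformly to zero.
\end{enumerate}
In particular, all the Bott--Chern classes $c_k(E)$, $k\geq 1$, of a numerically flat bundle vanish.
\end{thm}

\begin{thm}\label{sing}
Let $\cF$ be a strongly pseudo-effective reflexive sheaf on a normal compact K\"ahler space $(X,\omega_X)$, with $\deg\cF\leq0$. Then $\cF|_{X_\reg}$ is locally free, and it has a filtration by subbundles whose successive quotients are unitary flat.
\end{thm}

\noindent These statements compare with earlier work as follows.
\begin{enumerate}
\item \emph{No metric hypothesis is needed in Theorem \ref{main}.} The proof in \cite{DPS} shows that $c_2\cdot\omega^{n-2}=0$ and applies the equality case of the Bogomolov--L\"ubke inequality. To define this number one needs $\ddc\omega^{n-2}=0$. The widest previous results that we know of therefore assume the existence of a metric which is both Gauduchon and astheno-K\"ahler: see Li, Nie and Zhang \cite{LNZ} for nef bundles and Chen \cite{Chen} for pseudo-effective ones.
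\item \emph{The singularities in Theorem \ref{sing} are arbitrary.} The theorem is due to Hosono, Iwai and Matsumura \cite{HIM} for projective manifolds and to Wu \cite{Wu} for K\"ahler manifolds. The singular versions in \cite{HP,Gac} concern projective varieties that are smooth in codimension two or klt. They also go through the second Chern class, which we never use.
\end{enumerate}

We now state the Bochner principle. Let $\cF$ be polystable of degree zero, so that $V$ has a Hermite--Einstein metric $h$ (Theorem \ref{HE}). Fix a fibre $V_0$ of $V$. Let $K\subset U(V_0)$ be the closure of the holonomy group of $h$. Let $H\subset K$ be the restricted holonomy group, and $\fh$ its Lie algebra.

\begin{thm}\label{bochner}
In either setting, let $\cF$ be polystable of degree zero.
\begin{enumerate}
\item[\rm(1)] Every positive weight on $\cF$ is invariant under parallel transport. Restriction to $V_0$ is a bijection from the positive weights to the psh functions $\varphi_0\not\equiv-\infty$ on $V_0$ which satisfy $\varphi_0(t\xi)=\varphi_0(\xi)+\log|t|^2$ and are invariant under $K$ and $\exp(i\fh)$.
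\item[\rm(2)] Assume that $H$ is closed, which holds if $\fh$ is semisimple. Then $\cF$ is pseudo-effective if and only if there is a non-constant $H$-invariant polynomial on $V_0$.
\end{enumerate}
\end{thm}

\noindent The proof goes along the following lines. The function $u=\varphi-\log|\xi|_h^2$ lives on the bundle of lines in $V$. Its maximum on the fibres is subharmonic with at most logarithmic poles, hence constant. A fibre integral then shows that $u$ is parallel. For a parallel function, plurisubharmonicity gives a sign to the derivative along each curvature endomorphism, and the Hermite--Einstein equation says that these derivatives add up to zero. To obtain flatness we apply this on the orbit of a highest weight vector, after letting $\ep\to0$. The mean-value inequality guarantees that the limit is not identically $-\infty$.
\medskip

Here are two applications. For projective varieties they are due to H\"oring and Peternell \cite{HP} and to Gachet \cite{Gac}, under the restrictions on singularities mentioned above. They go back to the rank two case treated by Nakayama \cite[Chapter IV]{Nak}.

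\begin{cor}\label{sym}
In either setting, let $\cF$ be pseudo-effective of degree zero. Assume that all the reflexive symmetric powers $S^{[m]}\cF$, $m\geq1$, are stable. Then $\cF|_{X_\reg}$ is a unitary flat bundle.
\end{cor}

\begin{cor}\label{CY}
Let $X$ be a compact K\"ahler space with klt singularities and $c_1(X)=0$. The following are equivalent: $T_X$ is pseudo-effective; $\Omega_X^{[1]}$ is pseudo-effective; some finite quasi-\'etale cover of $X$ has a torus of positive dimension as a factor.
\end{cor}

\begin{remark}
Theorem \ref{main} extends to numerically flat vector bundles on all normal compact complex spaces (Corollary \ref{normal}). We do not treat non-locally-free sheaves on non-K\"ahler spaces. Hermite--Einstein metrics in that generality are constructed in \cite{Pan}.
\end{remark}

\tableofcontents

\section{Mean-value inequality}

\subsection{Hermite--Einstein metrics}
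We write $\Delta=\Tr_\omega\ddc$. Integrals over $X_0$ are taken against $\omega^n$.

In setting (K), the set $X\setminus X_0$ has codimension at least two. Choose a projective resolution $\pi\colon Y\to X$, isomorphic over $X_0$, such that $Y\setminus X_0=\bigcup D_i$ is a simple normal crossing divisor. Let $s_i$ be a section defining $D_i$. For suitable $e_i>0$ and suitable metrics on the $\cO(D_i)$, the form
\[
\omega_Y:=\pi^\star\omega_X+\ddc\sum e_i\log|s_i|^2
\]
extends from $X_0$ to a K\"ahler form on $Y$.

For Corollary \ref{CY} we need slightly more generality. In all statements about \emph{positive} weights, $\omega$ may be any K\"ahler metric on $X_0$ of the form $\omega_X+\ddc\rho_0$ with $\rho_0$ bounded. Otherwise $\rho_0=0$. We put
\[
\psi:=\sum e_i\log|s_i|^2-\rho_0-C\leq-1,\qquad\text{so that}\qquad \omega+\ddc\psi=\omega_Y\ \text{ on }X_0 .
\]
In setting (G) we put $\psi:=-1$.

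Generators $\xi_1,\dots,\xi_m$ of $\cF^\star$ on an open set $U\subset X$ define a quotient norm on $V|_{U\cap X_0}$, namely
\[
|\xi|_U:=\min\Big\{|t|\ :\ \xi=\sum t_j\xi_j(x)\Big\}.
\]
We call a metric $h$ on $V$ \emph{moderate} if $X$ is covered by such sets $U$ on which $|\xi|^2_U\leq Ce^{-N\psi}|\xi|^2_h$ for some constants $C,N$. In setting (G) every smooth metric is moderate.

\begin{thm}[\cite{LY} for (G); \cite{CGN} for (K)]\label{HE}
If $\cF$ is polystable, then $V$ has a smooth moderate metric $h$ such that $\Tr_\omega\, i\Theta(V,h)=c\,\Id$. The constant $c$ is a positive multiple of $-\deg\cF$.
\end{thm}

\noindent In setting (K), this is \cite[Theorem 1.2]{CGN} applied to the stable summands of $\cF^\star$. Moderation is the lower bound in part (ii) of that theorem.

\begin{lemme}\label{growth}
If $\varphi$ is an $\ep$-weight and $h$ is moderate, then $\varphi-\log|\xi|^2_h\leq C-N\psi$ for some constants $C,N$.
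\end{lemme}

\begin{proof}
In setting (G) this follows from upper semicontinuity. In setting (K), let $\rho$ be a potential of $\omega_X$ on $U$. The function
\[
(x,t)\mapsto\varphi\Big(\sum t_j\xi_j(x)\Big)+\ep\rho(x)
\]
is psh on $(U\cap X_0)\times\CC^m$. By the Grauert--Remmert extension theorem it extends to the normal space $U\times\CC^m$. It is therefore bounded above on $U'\times\{|t|\leq1\}$ for $U'\Subset U$. By homogeneity, $\varphi\leq C+\log|\xi|^2_U$ over $U'$.
\end{proof}

\subsection{Subsolutions with logarithmic poles}
We use the following form of the inequality of \cite{GPS}.

\begin{thm}[{\cite[Theorem 1.1]{GPSS}}]\label{gps}
Let $\omega_t:=\pi^\star\omega_X+t\omega_Y$, $0<t\leq1$. There is a constant $C$, independent of $t$, such that every smooth function $v$ on $Y$ with $\Delta_{\omega_t}v\geq-a$, $a\geq0$, satisfies
\[
\sup_Yv\leq\frac1{\Vol_t}\int_Yv\,\omega_t^n+Ca,\qquad \Vol_t:=\int_Y\omega_t^n .
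\]
\end{thm}

\noindent The cited theorem bounds the Green functions from below, which gives this inequality by Green's formula. Its hypotheses hold because the classes $\{\omega_t\}$ are bounded and $\pi^\star\omega_X^n\leq\omega_t^n\leq C\omega_Y^n$.

\begin{proposition}\label{mv}
Let $v\in L^1_{\rm loc}(X_0)$ satisfy $v\leq C-N\psi$, and $\Delta v\geq-a$ in the sense of distributions, where $a\geq0$.
\begin{enumerate}
\item[\rm(a)] If $a=0$, then $v$ is constant.
\item[\rm(b)] In setting {\rm(K)} with $\omega=\omega_X$, we have
\[
\operatorname*{ess\,sup}_{X_0}v\leq\frac1{\Vol}\int_{X_0}v+C_0a,\qquad \Vol:=\int_{X_0}\omega^n,
\]
where $C_0$ does not depend on $v$, $a$, $C$ or $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
In setting (G), part (a) is the strong maximum principle. So we consider setting (K).
\smallskip

\noindent$\bullet$ \emph{Cut-off functions.} Products of currents with bounded potentials do not charge analytic sets. Since the $D_i$ are exceptional, $D_i\cdot\{\pi^\star\omega_X\}^{n-1}=0$. Hence $\int_{X_0}\omega_Y\wedge\omega^{n-1}=\int_{X_0}\omega^n$. This means that $\Delta\psi=\Tr_\omega\omega_Y-n$ is integrable, with integral zero.

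Let $\kappa:=\min(\max(-\psi,R),2R)-R$. The function $\kappa-R$ has compact support, so
\[
\int_{R<-\psi<2R}|\partial\psi|^2=\int(\kappa-R)\Delta\psi=\int\kappa\,\Delta\psi\leq R\int_{-\psi>R}|\Delta\psi|=o(R).
\]
Fix a smooth non-increasing function $\theta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\theta_R:=\theta(-\psi/R)$. The previous estimate gives
\begin{equation}\label{cut}
\int|\partial\theta_R|^2+\int|\Delta\theta_R|=o(1/R).
\end{equation}
For $k\in\mathbb R$, the function $v_k:=\max(v,k)$ satisfies $\Delta v_k\geq-a$. Moreover $|v_k|=O(R)$ on the support of $\theta_R$.
\smallskip

\noindent$\bullet$ \emph{Proof of} (a). By \eqref{cut}, $\int\theta_R\Delta v_k=\int v_k\Delta\theta_R\to0$. Thus $v_k$ is harmonic for every $k$. If $v$ were not constant, some $v_k$ would be a non-constant harmonic function attaining its minimum. This is impossible.
\smallskip

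\noindent$\bullet$ \emph{Proof of} (b). Let $\sigma\geq0$ be smooth, with compact support in $X_0$ and $\int\sigma=1$. Solve on $Y$
\[
\Delta_{\omega_t}g_t=\frac1{\Vol_t}-\sigma\,\frac{\omega^n}{\omega_t^n},\qquad\inf_Y g_t=0.
\]
Theorem \ref{gps} applied to $-g_t$ gives $\int g_t\,\omega_t^n\leq C_0$, with $C_0$ independent of $t$ and $\sigma$. Applied to $g_t$, it then gives $g_t\leq C(1+\sup\sigma)$. By interior elliptic estimates, a subsequence converges on $X_0$ to a bounded smooth function $g\geq0$ with
\[
\Delta g=\frac1\Vol-\sigma,\qquad\int g\leq C_0.
\]

The function $\zeta:=\theta_{2R}-\theta_{R/2}$ is non-negative and equals $1$ on the support of $\partial\theta_R$. Its support has volume $o(1/R)$, because $\psi$ is integrable. Therefore
\[
2\int\zeta|\partial g|^2=\int g^2\Delta\zeta-2\int\zeta g\,\Delta g=o(1/R).
\]
Together with \eqref{cut} and the Cauchy--Schwarz inequality, this yields
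\[
-aC_0\leq\int\theta_Rg\,\Delta v_k=\int v_k\,\Delta(\theta_Rg)=\int\theta_Rv_k\Big(\frac1\Vol-\sigma\Big)+o(1).
\]
Letting $R\to\infty$ and then $k\to-\infty$, we get $\int v\sigma\leq\frac1\Vol\int v+C_0a$. Since $\sigma$ is arbitrary, (b) follows.
\end{proof}

\section{Comparison with the Hermite--Einstein metric}

Let $h$ be a moderate metric on $V$ with $\Tr_\omega\, i\Theta=c\,\Id$. Define $K$, $H$ and $\fh$ as in the introduction. By the Ambrose--Singer theorem, $\fh$ is spanned by the parallel transports to $V_0$ of the curvature endomorphisms. Since $\Theta$ has type $(1,1)$, the endomorphisms $\Theta(x,Jx)$, with $x$ a real tangent vector, suffice. The algebra $\fh$ is normalised by $K$.

We denote by $\PP(V)$ the bundle of \emph{lines} in $V$. Let $Z\subset\PP(V_0)$ be a compact complex submanifold of dimension $d$, such that $K$ preserves $Z$ and permutes its components transitively. We will take either $Z=\PP(V_0)$ or the orbit of a highest weight line. Parallel transport of $Z$ gives a connected fibre bundle
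\[
p\colon\cZ\to X_0,\qquad\cZ\subset\PP(V).
\]
The horizontal spaces of the Chern connection are complex and tangent to $\cZ$. Hence $\cZ$ is a complex submanifold.

The closed form $\eta:=\ddc\log|\xi|^2_h$ on $\cZ$ splits as $\eta_{\rm ver}+\eta_{\rm hor}$. Here $\eta_{\rm ver}$ is the Fubini--Study form of the fibres, extended by zero on horizontal vectors, and
\begin{equation}\label{hor}
\eta_{\rm hor}=-\frac{\langle i\Theta\,\xi,\xi\rangle}{|\xi|^2},\qquad\Tr_\omega\eta_{\rm hor}=-c.
\end{equation}
We consider quasi-psh functions $u\not\equiv-\infty$ on $\cZ$ such that
\begin{equation}\label{class}
\eta+\ep\omega+\ddc u\geq0,\qquad u\leq C-N\psi .
\end{equation}
By Lemma \ref{growth}, an $\ep$-weight $\varphi$ gives such a function $u=\varphi-\log|\xi|^2_h$, provided it is not identically $-\infty$ over $\cZ$.

\begin{lemme}\label{max}
If $u$ satisfies \eqref{class}, then $M(x):=\max_{p^{-1}(x)}u$ satisfies $\Delta M\geq c-n\ep$. Moreover $c\leq n\ep$.
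\end{lemme}

\begin{proof}
The function $M$ is upper semicontinuous, because $p$ is proper. Suppose that a smooth function $f$ touches $M$ from above at $x$. Then $f\circ p$ touches $u$ from above at some point $z$ over $x$. Hence $\eta+\ep\omega+\ddc(f\circ p)\geq0$ at $z$. Taking the trace over the horizontal space gives $\Delta f(x)\geq c-n\ep$, by \eqref{hor}.

Thus $M\not\equiv-\infty$ is a viscosity subsolution of a linear elliptic equation with smooth coefficients. Such a function is locally integrable, is a subsolution in the sense of distributions, and equals its essential upper limit at every point \cite{HL}. If $c>n\ep$, Proposition \ref{mv}(a) makes $M$ constant, which contradicts $\Delta M>0$.
\end{proof}

The next statement is the core of the article.

\begin{proposition}\label{core}
Assume that $c=0$, and let $u$ satisfy \eqref{class} with $\ep=0$. Put $\varphi:=u+\log|\xi|^2_h$ on the cone over $\cZ$. Then $\varphi$ is invariant under parallel transport. Its restriction $\varphi_0$ to the cone over $Z$ is invariant under $K$ and $\exp(i\fh)$.
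\end{proposition}

\begin{proof}
We use the following remark twice. Suppose that the derivative of a quasi-psh function along a smooth vector field vanishes as a distribution. Then the function is invariant under the flow almost everywhere. It is in fact invariant everywhere, since it equals its essential upper limit at each point.
\smallskip

\noindent$\bullet$ \emph{The function $u$ is parallel.} By Lemma \ref{max} and Proposition \ref{mv}(a), $M$ is constant. Hence $f:=e^{u/2}$ is bounded. By \eqref{hor} we have $\eta_{\rm hor}\wedge\omega^{n-1}=0$. The form $\Omega:=\eta^d\wedge\omega^{n-1}$ on $\cZ$ therefore satisfies
\begin{equation}\label{Omega}
\Omega=\eta_{\rm ver}^d\wedge\omega^{n-1}\geq0,\qquad\eta\wedge\Omega=0.
\end{equation}

Locally, $f$ is the product of a bounded psh function and a smooth one, so $f\in W^{1,2}_{\rm loc}$. We have the inequality of currents
\[
\ddc f^2\geq2i\,\partial f\wedge\dbar f-f^2\eta .
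\]
For smooth $u$ this follows from $\ddc f^2=f^2\ddc u+4i\,\partial f\wedge\dbar f$. The general case follows by local regularisation and weak lower semicontinuity of the gradient term.

The fibre integral $m:=p_\star(f^2\eta^d)$ is a bounded function on $X_0$. Since $\eta$ is closed, \eqref{Omega} gives
\[
\ddc m\wedge\omega^{n-1}=p_\star\big(\ddc f^2\wedge\Omega\big)\geq2\,p_\star\big(i\,\partial f\wedge\dbar f\wedge\Omega\big)\geq0 .
\]
By Proposition \ref{mv}(a), $m$ is constant. Hence $i\,\partial f\wedge\dbar f\wedge\Omega=0$. By \eqref{Omega}, this form is a volume form multiplied by the squared norm of the horizontal derivative of $f$.

So $f$ is invariant under the flows of horizontal lifts of vector fields on $X_0$. In other words, $u$ and $\varphi$ are parallel. In particular $\varphi_0$ is invariant under the holonomy group. By upper semicontinuity, $\varphi_0(k\xi)\geq\varphi_0(\xi)$ for all $k$ in the closure $K$. Applying this also to $k^{-1}$ gives equality.
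\smallskip

\noindent$\bullet$ \emph{Invariance under $\exp(i\fh)$.} Let $x$ be a local real vector field on $X_0$. Let $\tilde x$ be its horizontal lift to the cone over $\cZ$; then $J\tilde x$ is the lift of $Jx$. For any distribution $\varphi$ on a complex manifold,
\begin{equation}\label{levi}
2\,\ddc\varphi(\tilde x,J\tilde x)=\tilde x\tilde x\varphi+(J\tilde x)(J\tilde x)\varphi+\big(J[\tilde x,J\tilde x]\big)\varphi .
\end{equation}
The bracket $[\tilde x,J\tilde x]$ is the sum of a horizontal field and of the vertical field $-B_x^\sharp$. Here $B_x:=\Theta(x,Jx)$, and $B^\sharp$ denotes the field $\xi\mapsto B\xi$. Our function $\varphi$ is psh and is annihilated by all horizontal fields. So \eqref{levi} reduces to
\[
(iB_x)^\sharp\varphi\leq0 .
\]

Now let $x_1,Jx_1,\dots,x_n,Jx_n$ be a local orthonormal frame. The Hermite--Einstein equation with $c=0$ reads $\sum_jB_{x_j}=0$. The non-positive distributions $(iB_{x_j})^\sharp\varphi$ add up to zero, so each of them vanishes. It follows that $\varphi$ is invariant under $\exp(itB_x)$, for every real $t$ and every tangent vector $x$.

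Since $\varphi$ is parallel, $\varphi_0$ is invariant under $\exp(itB)$ for all the transports $B$ of these endomorphisms. These span $\fh$. The stabiliser of $\varphi_0$ among the linear automorphisms of the cone over $Z$ is a closed subgroup, so its Lie algebra contains $i\fh$.
\end{proof}

\section{Proof of Theorem \ref{bochner}}

The proof applies to any moderate Hermite--Einstein metric with $c=0$.
\smallskip

\noindent$\bullet$ \emph{Proof of} (1). Proposition \ref{core}, with $Z=\PP(V_0)$, shows that a positive weight is parallel and that its restriction has the stated invariance. A parallel function is determined by its restriction to $V_0$.

Conversely, let $\varphi_0$ be as in the statement. Since it is $K$-invariant, it extends to a parallel function $\varphi$ on $V$. Over a ball in $X_0$ there is a frame, obtained from $V_0$ by parallel transport, whose connection form has values in $\fh$. By the Koszul--Malgrange theorem, this frame can locally be made holomorphic by a gauge transformation with values in the group generated by $\exp(\fh\oplus i\fh)$. That group preserves $\varphi_0$. So in the new frame $\varphi(x,\xi)=\varphi_0(\xi)$, which is psh.
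\smallskip

\noindent$\bullet$ \emph{Proof of} (2). As $H$ is compact, $H^\CC=H\exp(i\fh)$ is a reductive algebraic group. Suppose that $\cF$ is pseudo-effective. Take $\varphi_0$ as in (1), and $\xi$ with $\varphi_0(\xi)>-\infty$. We have
\[
\varphi_0(\xi)=\varphi_0(g\xi)\leq C+\log|g\xi|^2\qquad(g\in H^\CC).
\]
So the closure of the orbit of $\xi$ does not contain $0$, and an invariant polynomial separates it from $0$.

Conversely, suppose that the space of $H$-invariant homogeneous polynomials of some degree $m>0$ is non-zero. It is stable under $K$, because $H$ is normal. If $(P_j)$ is an orthonormal basis of it, then $\varphi_0:=\frac1m\log\sum|P_j|^2$ satisfies the conditions in (1). \qed

\section{Proof of Theorems \ref{main} and \ref{sing}}

\subsection{The stable case}

\begin{proposition}\label{stable}
In either setting, let $\cF$ be stable and strongly pseudo-effective. Then $\deg\cF\geq0$. If $\deg\cF=0$, then $\cF|_{X_\reg}$ is a unitary flat bundle.
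\end{proposition}

\begin{proof}
Let $h$ be the metric of Theorem \ref{HE}. Lemma \ref{max} gives $c\leq n\ep$ for all $\ep>0$, that is, $\deg\cF\geq0$. Assume that the degree is zero and, by contradiction, that $\fh\neq0$.

The Lie algebra of $K$ is the direct sum of the ideal $\fh$ and a complementary ideal. Choose an irreducible summand of $V_0$, for the identity component of $K$, on which $\fh$ acts non-trivially. Let $\xi$ be a highest weight vector in it. The summand is a tensor product of irreducible representations of the two ideals, so the highest weight does not vanish on $\fh$. Thus
\begin{equation}\label{hw}
B\xi=i\lambda\xi\qquad\text{for some }B\in\fh\text{ and some real }\lambda\neq0.
\end{equation}
The orbit $Z:=K\cdot[\xi]$ is a finite union of flag manifolds, so Section 3 applies to it.

Let $\varphi_\ep$ be $\ep$-weights as in the definition of strong pseudo-effectivity. They are finite on the unit sphere of almost every fibre. Hence $u_\ep:=(\varphi_\ep-\log|\cdot|^2_h)|_\cZ$ is not identically $-\infty$, and it satisfies \eqref{class}. Let $M_\ep$ be its maximum on the fibres.

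We claim that, after adding constants, the $u_\ep$ are non-positive and do not tend to $-\infty$ locally uniformly along any sequence $\ep\to0$. In setting (G) the manifold $\cZ$ is compact, and it suffices to normalise by $\sup u_\ep=0$. In setting (K) the suprema could a priori escape to $X\setminus X_0$. However, Lemma \ref{max} and Proposition \ref{mv}(b) show that $M_\ep$ is bounded above. With the normalisation $\sup M_\ep=0$, they also give
\[
\frac1\Vol\int_{X_0}|M_\ep|\leq C_0n\ep .
\]
So the supremum of $M_\ep$ on a fixed ball in $X_0$ tends to $0$. This proves the claim.

Since $\cZ$ is connected, a subsequence of the $u_\ep$ converges in $L^1_{\rm loc}$ to a quasi-psh function $u\leq0$ with $\eta+\ddc u\geq0$. By Proposition \ref{core} and \eqref{hw}, the corresponding function $\varphi_0$ satisfies
\[
\varphi_0(\xi)=\varphi_0(e^{iB}\xi)=\varphi_0(e^{-\lambda}\xi)=\varphi_0(\xi)-2\lambda .
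\]
Hence $\varphi_0(\xi)=-\infty$. But $K$ is transitive on $Z$ and $u$ is parallel, so $u\equiv-\infty$. This is a contradiction.

Thus $h$ is flat on $X_0$. Since $\pi_1(X_0)=\pi_1(X_\reg)$, the flat bundle extends to $X_\reg$. By reflexivity, the extension coincides with $\cF^\star|_{X_\reg}$.
\end{proof}

\subsection{Weights on exterior powers}
Let $\varphi$ be an $\ep$-weight. For linearly independent vectors $\xi_1,\dots,\xi_q$ in a fibre of $V$, put
\[
\Phi(\xi_1,\dots,\xi_q):=-\log\operatorname{vol}\Big\{t\in\CC^q\ :\ \varphi\Big(\sum t_j\xi_j\Big)<0\Big\}.
\]

\begin{lemme}\label{wedge}
Suppose that $\varphi$ is bounded on the unit sphere of almost every fibre. Fix a smooth metric on $V$.
\begin{enumerate}
\item[\rm(a)] Changing the $\xi_j$ by $A\in GL_q(\CC)$ adds $\log|\det A|^2$ to $\Phi$.
\item[\rm(b)] The difference $\Phi-\log|\xi_1\wedge\dots\wedge\xi_q|^2$ is bounded above, locally over $X_0$. It is bounded on almost every fibre.
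\item[\rm(c)] $\Phi$ is quasi-psh, and $\ddc\Phi\geq-2q\ep\omega$.
\end{enumerate}
\end{lemme}

\begin{proof}
Part (a) is a change of variables. Part (b) follows by comparing $\varphi$ with $\log|\xi|^2$.

For (c), choose locally on $X_0$ a function $\rho$ with $\omega\leq\ddc\rho\leq2\omega$. Over a Stein open set in the space of $q$-tuples, the domain $\{\varphi(\sum t_j\xi_j)+\ep\rho<0\}$ is pseudoconvex. Its fibres are balanced domains in $\CC^q$. Their Bergman kernel at the origin is therefore the inverse of their volume, namely $e^{\Phi+q\ep\rho}$. By Berndtsson's theorem \cite[Theorem 1.1]{Ber}, the logarithm of the Bergman kernel of the fibres of a pseudoconvex domain is psh in all the variables.
\end{proof}

\subsection{End of the proof}
We prove Theorem \ref{sing} and the implication (ii)$\Rightarrow$(iii) of Theorem \ref{main} together, by induction on the rank. Let $\varphi_\ep$ be weights expressing strong pseudo-effectivity, and let $\Phi_\ep$ be the associated functions.
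\smallskip

\noindent$\bullet$ \emph{A stable subsheaf of the dual.} Let $\cW\subset\cF^\star$ be saturated, of rank $q>0$. It is a subbundle outside a set of codimension two. Evaluating $\Phi_\ep$ on its local frames gives weights on the rank one reflexive sheaf $(\det\cW)^\star$, by Lemma \ref{wedge}. So this sheaf is strongly pseudo-effective, and Proposition \ref{stable} gives $\deg\cW\leq0$.

Taking $\cW=\cF^\star$, we find that $\deg\cF=0$. Now choose $\cW$ of degree zero and of minimal rank. It is reflexive and stable. By Proposition \ref{stable}, $\det\cW$ is unitary flat on $X_\reg$.
\smallskip

\noindent$\bullet$ \emph{It is a subbundle on $X_0$.} For a local holomorphic frame $w_1,\dots,w_q$ of $\cW$, consider
\[
g_\ep:=\Phi_\ep(w_1,\dots,w_q)-\log|w_1\wedge\dots\wedge w_q|^2,
\]
where the norm is the flat one on $\det\cW$. This function does not depend on the frame. It is defined outside a set of codimension two, is finite almost everywhere, and satisfies $\ddc g_\ep\geq-2q\ep\omega$. So it extends to $X$.

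The functions $g$ with $\ddc g\geq-\omega$ and $\sup g=0$ form a bounded set in $L^1$, as one sees on a resolution of $X$. Their Lelong numbers at a given point $x\in X_0$ are therefore bounded. Thus the Lelong number of $g_\ep$ at $x$ is $O(\ep)$.

Let $\iota\colon\det\cW\to\Lambda^qV$ be the natural map. By Lemma \ref{wedge}(b), $g_\ep\leq\log|\iota|^2+C_\ep$ near $x$. If $\iota$ vanished at $x$, the Lelong numbers would be bounded below independently of $\ep$. So $\iota$ has no zero on $X_0$. Its values are decomposable, hence they define a subbundle of $V$. This subbundle agrees with $\cW$ generically, and so everywhere on $X_0$, because both are saturated.
\smallskip

\noindent$\bullet$ \emph{The induction step.} The restrictions of the $\varphi_\ep$ to $\cW$ show that $\cW^\star$ is strongly pseudo-effective. In setting (G) it is now known to be locally free. So Proposition \ref{stable} applies in both settings, and $\cW^\star$ is unitary flat on $X_\reg$. If $\cW=\cF^\star$, we are done.

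Otherwise put $\cS:=(\cF^\star/\cW)^\star$, a reflexive sheaf of degree zero. On $X_0$ we have an exact sequence of vector bundles
\begin{equation}\label{ext}
0\to\cS\to\cF\to\cW^\star\to0 .
\end{equation}
Take a local flat unitary frame $(w_j)$ of $\cW$, and consider the function
\[
\xi\mapsto\Phi_\ep(w_1,\dots,w_q,\xi),
\]
extended by $-\infty$ on $\cW$. By Lemma \ref{wedge}, it is independent of the frame and descends to $V/\cW$. There it defines a $2(q+1)\ep$-weight on $\cS$, which is bounded on the unit sphere of almost every fibre. By induction, $\cS|_{X_\reg}$ is locally free and has the required filtration.

This finishes the proof in setting (G). In setting (K), the set $X_\reg\setminus X_0$ has codimension at least three, because $\cF$ is reflexive. By Scheja's theorem, $H^1(U\cap X_0,\cO)=0$ for a small ball $U\subset X_\reg$. So \eqref{ext} splits on $U\cap X_0$. By reflexivity, it is then a split exact sequence of vector bundles on $U$. Theorem \ref{sing} is proved.
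\smallskip

\noindent$\bullet$ \emph{The other implications in Theorem \ref{main}.} Assume (iii), and choose a smooth splitting of the filtration. Rescale the flat metrics on the quotients by successive powers of a small parameter. Then the second fundamental forms and their derivatives tend to zero, which gives (iv). The implication (iv)$\Rightarrow$(i) is immediate.

Assume (i). By the definition of nefness, $\cO(1)$ has smooth metrics with curvature at least $-\ep\omega'$, where $\omega'$ is a fixed Hermitian metric on the projectivised bundle. We may take $\omega'=\eta+C\omega$, where $\eta$ is the curvature of the metric on $\cO(1)$ induced by a Hermitian metric on $E$. A convex combination of the two metrics on $\cO(1)$, with coefficients $\frac1{1+\ep}$ and $\frac\ep{1+\ep}$, has curvature at least $-C\ep\omega$. So $E$ is strongly pseudo-effective, and so is $E^\star$. The first step above, applied to $E^\star$, gives $\deg E\leq0$. This proves (ii).

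Finally, the Bott--Chern classes vanish by (iii) and the Whitney formula. \qed

\section{Applications}

\subsection{Proof of Corollary \ref{sym}}
A $K$-stable subspace of $S^mV_0^\star$ gives a parallel holomorphic projector of $S^m\cF$ on $X_0$. This projector extends to $S^{[m]}\cF$. Stable sheaves are simple, so all the representations $S^mV_0^\star$ of $K$ are irreducible.

The group $K$ permutes the weight spaces $W_j\subset V_0^\star$ of the centre of $\fh$. If there were at least two of them, $\bigoplus_jS^2W_j$ would be a proper $K$-stable subspace of $S^2V_0^\star$. So the centre of $\fh$ acts by scalars. By Theorem \ref{bochner}(1) and the homogeneity of $\varphi_0$, these scalars vanish. Hence $\fh$ is semisimple.

By Theorem \ref{bochner}(2), some $S^mV_0^\star$ with $m>0$ has non-zero $H$-invariants. They form a $K$-stable subspace, so $H$ acts trivially on $S^mV_0^\star$. As $H$ is connected, it is trivial, and $h$ is flat. The flat structure extends to $X_\reg$ as in Proposition \ref{stable}. \qed

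\subsection{Proof of Corollary \ref{CY}}
Here $X_0=X_\reg$. Let $\omega=\omega_X+\ddc\rho_0$ be the singular Ricci-flat metric. Its potential $\rho_0$ is bounded \cite{EGZ}. It is smooth on $X_\reg$, and the Laplacian estimate of \cite{Pau} gives
\[
C^{-1}e^{N\psi}\omega_Y\leq\omega\leq Ce^{-N\psi}\omega_Y .
\]
Local generators of $T_X$ and of $\Omega^{[1]}_X$ are meromorphic on $Y$, and they generate these sheaves away from $\bigcup D_i$. Hence the metrics induced by $\omega$ on the two sheaves are moderate. They are Hermite--Einstein with $c=0$, so Section 4 applies to them.

We now use the holonomy and decomposition theorems \cite[Theorem C]{CGGN} and \cite[Theorem A]{BGL}. The restricted holonomy representation of $\omega$ is $\CC^q\oplus\bigoplus V_j$. The action on $\CC^q$ is trivial, and $q$ is the largest dimension of a torus factor of a finite quasi-\'etale cover of $X$. The group $H$ is the product of the groups $SU(V_j)$ or $Sp(V_j)$, with $\dim V_j\geq2$.

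The complexification of $H$ has a dense orbit in $\bigoplus V_j$, and also in its dual. So non-constant invariant polynomials exist, on either representation, exactly when $q>0$. We conclude by Theorem \ref{bochner}(2). \qed

\subsection{Vector bundles on normal spaces}

\begin{cor}\label{normal}
Let $E$ be a vector bundle on a normal compact complex space $X$, not necessarily K\"ahler. Let $\pi\colon Y\to X$ be a resolution, and assume that $\pi^\star E$ is numerically flat. Then $E$ has a filtration by subbundles whose successive quotients are defined by unitary representations of $\pi_1(X)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} on $Y$, and let $S\subset\pi^\star E$ be the first step of the filtration. Let $F$ be a reduced irreducible component of a fibre of $\pi$. A holomorphic section of a unitary flat bundle on $F$ has constant norm, by the maximum principle. It is therefore parallel.

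The bundle $\pi^\star E$ is trivial on $F$, and the Pl\"ucker coordinates of $S|_F$ are sections of $(\det S)^\star$. So the corresponding map from $F$ to a Grassmannian is constant. The fibres of $\pi$ are connected and $X$ is normal, hence $S=\pi^\star S_X$ for a subbundle $S_X\subset E$.

A local frame of $S_X$ is parallel along the fibres of $\pi$, by the first remark. So the local system of flat sections of $S$ is trivial on each fibre, and thus on a neighbourhood of it. By normality, its frames descend to $X$. We conclude by induction, applied to $E/S_X$.
\end{proof}

\begin{thebibliography}{CGGN22}

\bibitem[BGL22]{BGL} B. Bakker, H. Guenancia, C. Lehn, \emph{Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties}, Invent. Math. 228 (2022).

\bibitem[Ber06]{Ber} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).

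\bibitem[CGN+23]{CGN} J. Cao, P. Graf, P. Naumann, M. P\u aun, T. Peternell, X. Wu, \emph{Hermite--Einstein metrics in singular settings}, arXiv preprint (2023).

\bibitem[Che21]{Chen} Y. Chen, \emph{A note on pseudo-effective vector bundles with vanishing first Chern class over non-K\"ahler manifolds}, C. R. Math. Acad. Sci. Paris (2021).

\bibitem[CGGN22]{CGGN} B. Claudon, P. Graf, H. Guenancia, P. Naumann, \emph{K\"ahler spaces with zero first Chern class: Bochner principle, Albanese map and fundamental groups}, J. Reine Angew. Math. 786 (2022).

\bibitem[DPS94]{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

\bibitem[EGZ09]{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Gac22]{Gac} C. Gachet, \emph{Positivity of the cotangent sheaf of singular Calabi--Yau varieties}, Math. Res. Lett. 29 (2022).

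\bibitem[GPSS24]{GPSS} B. Guo, D. H. Phong, J. Song, J. Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[GPS24]{GPS} B. Guo, D. H. Phong, J. Sturm, \emph{Green's functions and complex Monge--Amp\`ere equations}, J. Differential Geom. 127 (2024).

\bibitem[HL13]{HL} F. R. Harvey, H. B. Lawson, \emph{The equivalence of viscosity and distributional subsolutions for convex subequations: a strong Bellman principle}, Bull. Braz. Math. Soc. 44 (2013).

\bibitem[HP19]{HP} A. H\"oring, T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).

\bibitem[HIM22]{HIM} G. Hosono, M. Iwai, S. Matsumura, \emph{On projective manifolds with pseudo-effective tangent bundle}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[LNZ22]{LNZ} C. Li, Y. Nie, X. Zhang, \emph{Numerically flat holomorphic bundles over non-K\"ahler manifolds}, J. Reine Angew. Math. (2022).

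\bibitem[LY87]{LY} J. Li, S.-T. Yau, \emph{Hermitian--Yang--Mills connection on non-K\"ahler manifolds}, in: Mathematical aspects of string theory, World Scientific, 1987.

\bibitem[Mok87]{Mok} N. Mok, \emph{Uniqueness theorems of Hermitian metrics of seminegative curvature on quotients of bounded symmetric domains}, Ann. of Math. 125 (1987).

\bibitem[Nak04]{Nak} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Pan25]{Pan} C.-M. Pan, \emph{Gauduchon metrics and Hermite--Einstein metrics on non-K\"ahler varieties}, arXiv preprint (2025).

\bibitem[P\u au08]{Pau} M. P\u aun, \emph{Regularity properties of the degenerate Monge--Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008).

\bibitem[Wu22]{Wu} X. Wu, \emph{Strongly pseudo-effective and numerically flat reflexive sheaves}, J. Geom. Anal. 32 (2022).

\end{thebibliography}

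\end{document}
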